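\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\SDiff}{\mathrm{SDiff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Transport orbits of closed forms]{Transport orbits and relaxation of closed $(d-1)$-forms in dimension four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Transport preserves the whole dynamics of a divergence-free vector field, and in dimension three this obstructs the relaxation of its energy. We prove that on the torus of dimension $d\ge4$ only the rotation vectors survive in the energy topology. A smooth field lies in the $L^2$ closure of the volume-preserving orbit of an aperiodic field if and only if its distribution of rotation vectors is larger in the convex order. We also find the exact infimum in Arnold's variational problem, and we show that minimizing movements for the transportation metric converge, for all time, to the integrable flow of Brenier and Duan. These results follow from a relaxation theorem of Monge--Kantorovich type for closed $(d-1)$-forms.
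\end{abstract}
\maketitle

\section*{Introduction}

A closed $(d-1)$-form on $\T=(\R/\mathbb Z)^d$ is a divergence-free vector field $B$. A velocity field $v$ transports it, together with a volume form $\rho$, by
\begin{equation}\label{transport}
\partial_tB+\nabla\cdot(B\otimes v-v\otimes B)=0,\qquad \partial_t\rho+\nabla\cdot(\rho v)=0.
\end{equation}
Brenier and Duan \cite{BD} studied the gradient flow associated with the energy and the distance
\begin{equation}\label{energy}
\mathcal F[B,\rho]=\int_{\T}\frac{|B|^2}{2\rho},\qquad
\mathbf d^2=\inf\int_0^1\!\!\int_{\T}\rho|v|^2,
\end{equation}
where the infimum runs over smooth solutions of (\ref{transport}) joining two given states. They found that this flow is formally solved by moving each field line by the heat equation, and they proved that suitable superpositions of such loops are global dissipative solutions. Under the constraints $\rho=1$, $\nabla\cdot v=0$, the same descent is Moffatt's magnetic relaxation \cite{Mof,Br14}. The corresponding static problem, to find the least energy of a field under volume-preserving diffeomorphisms, is Arnold's variational problem, which goes back to Sakharov and Zeldovich \cite{Ar,AK}.

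All these problems depend on knowing which states can be approached by transport. Two smooth positive volume forms of equal mass can always be joined \cite{Mos}. For $B$, on the contrary, (\ref{transport}) preserves the field lines up to a diffeomorphism. In particular, lines moved by the heat equation may cross, and lines moved by (\ref{transport}) cannot. We answer the question in dimension $d\ge4$, for the following generic \cite{Ro} class of fields.

\begin{definition}
A smooth vector field $B$ preserving a smooth volume, with flow $\varphi_s$, is \emph{aperiodic} if it has finitely many zeros and its periodic orbits fill a null set. For any smooth divergence-free $B$, the \emph{rotation vector} is
$$\bar B(x)=\lim_{T\to\infty}\frac1T\int_0^TB(\varphi_s(x))\,ds\qquad\text{for a.e. }x,$$
and $\nu_B$ is the law of $\bar B$ under Lebesgue measure.
\end{definition}

Let $\Diff$ be the group of smooth diffeomorphisms isotopic to the identity, and $\SDiff$ the subgroup of those preserving Lebesgue measure. The orbit of $B$ is $\mathcal O(B)=\{X_*B:X\in\SDiff\}$.

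\begin{theorem}\label{orbit}
Let $d\ge4$ and let $B$ be divergence-free and aperiodic.

\noindent{\rm\bf(i)} A smooth divergence-free field $B'$ belongs to the $L^2$ closure of $\mathcal O(B)$ if and only if
\begin{equation}\label{order}
\int\psi\,d\nu_B\le\int\psi\,d\nu_{B'}\qquad\text{for every convex }\psi:\R^d\to\R.
\end{equation}
{\rm\bf(ii)} The value of Arnold's problem is
$$\inf_{X\in\SDiff}\int_{\T}|X_*B|^2=\int_{\T}|\bar B|^2 .$$
\end{theorem}

Thus $B$ can be relaxed to arbitrarily small energy exactly when $\bar B=0$. If $\bar B$ is constant, for instance if $B$ is ergodic, then $\mathcal O(B)$ is dense among \emph{all} divergence-free $L^2$ fields with the same mean. An explicit example with $\bar B=0$ is the steady Euler flow $(\nabla^\perp H(x_1,x_2),\nabla^\perp H(x_3,x_4))$ on $\mathbb T^4$, where $H(x,y)=\sin2\pi x\,\sin2\pi y$.

Our second result shows that the heat flow of field lines remains the gradient flow of (\ref{energy}) after the lines have crossed, in the sense of minimizing movements \cite{JKO,AGS}.

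\begin{theorem}\label{flow}
Let $d\ge4$, let $\rho^0>0$ be a smooth probability density, and let $B^0$ be a smooth divergence-free field such that $B^0/\rho^0$ is aperiodic. For $\tau>0$, choose inductively any state $(B^{k+1},\rho^{k+1})$ which minimizes
$$\mathcal F[B,\rho]+\frac1{2\tau}\mathbf d^2\big((B^k,\rho^k),(B,\rho)\big)$$
up to an error $\tau^3$. Let $X(t,s,a)$ solve $\partial_tX=\partial^2_{ss}X$ for $s\in\R$, where $X(0,\cdot,a)$ is the integral curve of $B^0/\rho^0$ through $a$, lifted to $\R^d$. Then, for every $t\ge0$, as $\tau\to0$ and $k\tau\to t$,
$$(B^k,\rho^k)\wto\int_{\T}\delta(x-X(t,0,a))\,(\partial_sX(t,0,a),1)\,\rho^0(a)\,da,$$
and $\mathcal F[B^k,\rho^k]\to\frac12\int|\partial_sX(t,0,a)|^2\rho^0(a)\,da$.
\end{theorem}

The limit is the superposition formula of \cite{BD}, with complete lines in place of loops.

Both theorems come from a statement in Lagrangian variables. By a \emph{map} we always mean $X(x)=x+\xi(x)$, the displacement $\xi:\T\to\R^d$ being part of the data. Given a divergence-free field $B$, we set
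$$D=B\cdot\nabla,\qquad jX=(X-\id,DX),\qquad \W=\{X:\ jX\in L^2\},$$
and give $\W$ the distance $\|jX-jY\|_2$. A map $X\in\W$ defines the pair
$$(B_X,\rho_X)(x)=\int_{\T}\delta(x-X(a))\,(DX(a),1)\,da.$$
For $X\in\Diff$, this is the result of transporting $(B,1)$ by $X$, and $\mathcal F[B_X,\rho_X]=\frac12\|DX\|_2^2$.

A random map $Y\in\W$ with $\E\|jY\|_2^2<\infty$ is called \emph{incompressible} if $\E\rho_Y=1$. A functional $\Lambda(X)=\int g(x,jX(x))\,dx$ is \emph{admissible} if $g(x,\xi,V)\ge0$ is measurable in $x$ and continuous in $(\xi,V)$, if $\sqrt g$ is uniformly Lipschitz in $V$, and if $\sqrt g\le g_0(x)+C(|\xi|+|V|)$ with $g_0\in L^2$.

\begin{theorem}\label{relax}
Let $d\ge4$ and let $B$ be divergence-free and aperiodic. For every admissible $\Lambda$,
$$\inf_{X\in\SDiff}\Lambda(X)=\inf\{\E\Lambda(Y):\ Y\text{ an incompressible random map}\}.$$
Moreover, $\SDiff$ is dense in $\{X\in\W:\rho_X=1\}$, and $\Diff$ is dense in $\W$.
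\end{theorem}

\subsection*{Miscellaneous remarks}

\subsubsection*{Remark 1}
The dimension is sharp in Theorems \ref{orbit} and \ref{relax}. On $\mathbb T^3$, the field $B=(\sin2\pi x_3,\cos2\pi x_3,0)$ is aperiodic, and $B'=2B$ satisfies (\ref{order}). But helicity is $L^2$-continuous, constant on $\mathcal O(B)$, and nonzero. Hence Theorem \ref{orbit}(i) fails for $d=3$. So does Theorem \ref{relax}, from which we derive it without using the dimension. We do not determine Arnold's infimum for $d=3$, and we do not treat fields with a positive measure of periodic orbits.

\subsubsection*{Remark 2}
In dimension three, lower bounds for the energy are due to Arnold \cite{Ar} and to Freedman and He \cite{FH}, while Freedman showed that the rotation field of a ball can be relaxed to zero energy (see \cite[Chapter III]{AK}). Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP} construct weak steady Euler flows as limits along an orbit. Obstructions to the density of orbits in the $C^1$ topology are studied in \cite{CCT}. We know of no earlier description of the $L^2$ closure of a generic orbit for $d\ge3$. Theorem \ref{orbit}(i) is the counterpart for vector fields of Ryff's description, by majorization, of the weak closure of the rearrangements of a function \cite{Ry}.

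\subsubsection*{Remark 3}
The closest predecessors of Theorem \ref{relax} are the $L^p$ approximation of maps by diffeomorphisms \cite{BG} and Shnirelman's approximation \cite{Sh} of Brenier's generalized flows \cite{Br89}. The latter needs three space dimensions, hence four in space-time, and concerns lines which are graphs over a time interval. Here the lines are recurrent and there need not be a global cross-section. We borrow from \cite{Br89,Sh} the use of random paths and the idea of passing thin streams through one another. The proof moves a small fraction $c$ of the fluid to the positions prescribed by $Y$, and then restores the volume at a cost $O(c^{3/2})$.

\section{Moving field lines through each other}

Throughout, $d\ge4$ and $n=d-1$. Measures are identified with their densities, and $\wto$ denotes weak-$*$ convergence. In this section, $b$ is a smooth vector field preserving a smooth probability density $\mu>0$, and $D$, $j$ refer to $b$.

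\subsection{Restoring the volume}

The following form of Moser's theorem needs no bound on the derivatives of the density to be corrected. It is proved in the Appendix.

\begin{lemma}\label{volume}
There are $c_0,C>0$, depending only on $d$, with the following property. Assume $\frac14\le\mu\le4$, and let $(1+h_k)\mu$ be smooth probability densities with $|h_k|\le c_0$ and $h_k\wto0$. Then there are $S_k\in\Diff$ pushing $(1+h_k)\mu$ to $\mu$, such that $S_k\to\id$ uniformly and
$$\limsup_k\int w\,|\nabla S_k-I|^r\le C\limsup_k\int w\,h_k^2$$
for every continuous $w>0$ and every integer $2\le r\le28$.
\end{lemma}

\subsection{Moving arcs}

Finitely many arcs can be moved at an arbitrarily small cost to the rest of the field.

\begin{lemma}\label{arcs}
Let $O$ be an open set on which $b\ne0$. Let $G$ be the time-one map of $v_t^i=\mu^{-1}\partial_lA_t^{il}$, where $A_t$ is smooth, skew-symmetric and supported in a compact subset of $O$. Let $\Gamma$ be a finite union of compact smooth arcs, $r<\infty$ and $\eps>0$. Then there is $\Psi\in\Diff$, preserving $\mu$ and supported in $O$, such that
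$$\Psi=G\text{ near }\Gamma,\qquad \|j\Psi-j\,\id\|_r<\eps.$$
\end{lemma}

\begin{proof}
Call a $\mu$-preserving $G\in\Diff$, supported in $O$, \emph{free} if the conclusion holds for all $\Gamma,r,\eps$. A product $G_2G_1$ of free maps is free: choose $\Psi_2$ for $(G_2,G_1\Gamma)$, and afterwards $\Psi_1$ for $(G_1,\Gamma)$, with an error small in terms of $\Psi_2$. If free maps $G_k$ converge to $G$ in $C^1$, then $G$ is free: use $GG_k^{-1}\Psi_k$. By the Trotter formulas for sums and brackets, the fields whose flows are free form a Lie algebra $\mathfrak g$, and time-dependent fields in $\mathfrak g$ have free flows. After applying a partition of unity to $A_t$, it suffices to show that $\mathfrak g$ contains all divergence-free fields compactly supported in a box with coordinates $(s,y)\in\R\times\R^n$, in which $b=\partial_s$ and $\mu=ds\,dy$.

First consider the field $\partial_sH\,\partial_{y_1}-\partial_{y_1}H\,\partial_s$, with flow $G_t$. It preserves $y'=(y_2,\dots,y_n)\in\R^{d-2}$. Since $d-2\ge2$, the projection of $\Gamma\cap\supp H$ on the variable $y'$ is a compact null set. Take a cutoff $0\le\chi(y')\le1$, equal to $1$ near this set, whose support has small measure. The map $\Psi(x)=G_{t\chi(y')}(x)$ preserves $\mu$ and equals $G_t$ near $\Gamma$. It is the identity outside a set of small measure, and $j\Psi$ is bounded independently of $\chi$. So this field is in $\mathfrak g$, and the same holds with any $y_i$ in place of $y_1$.

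A divergence-free field $v=(v^s,v^y)$ with $\int v^y\,ds=0$ is a sum of $n$ such fields, with $H_i=\int_{-\infty}^sv^{y_i}$. It remains to realize in $\mathfrak g$ every possible mean $\int v^y\,ds$. Let $V(y)$, $W(y)$, $a(s)$ have compact support, with $\int a'^2=1$. The fields $(-a\,\nabla\cdot V,a'V)$ and $(-a\,\nabla\cdot W,a'W)$ are in $\mathfrak g$. The $y$-component of their bracket is
$$a'^2(V\cdot\nabla W-W\cdot\nabla V)-aa''\big((\nabla\cdot V)W-(\nabla\cdot W)V\big),$$
and its mean is $\partial_l(V^lW-W^lV)$. By the Poincar\'e lemma with compact supports, these means span all compactly supported divergence-free fields in the variable $y$.
\end{proof}

\subsection{A cell problem}

To move a positive mass, we shall compress it onto arcs, move the arcs, and inflate it again. The next lemma provides an inflation which hardly disturbs a transverse stream of direction $e_1$. Let $\U$ be the unit ball of $\R^n$, and fix $q=11/4<n$.

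\begin{lemma}\label{cell}
For every $\gamma>0$ there exist a finite set $Z\subset\U$, a function $\chi\in C_c^\infty(\U;[0,1])$ with $\int_\U(1-\chi)<\gamma$, functions $0\le\omega_\eps\in C^\infty_c(\U)$, and diffeomorphisms $Q=Q_{\kappa,\eps}$ of $\U$ with the following properties. The maps $Q$ depend smoothly on $(\kappa,\eps)\in[0,\frac12]\times(0,1]$. They are the identity for $\kappa=0$, and also outside a fixed compact set. Moreover:
\begin{itemize}
\item[(a)] $Q$ pushes $1-\kappa+\kappa\omega_\eps$ to $1-\kappa+\kappa\chi$.
\item[(b)] As $\eps\to0$, $\omega_\eps\to0$ uniformly away from $Z$. In a fixed neighborhood of each $z\in Z$,
$$\omega_\eps(z+\eta)=C_\eps\,\eps^n(\eps^2+|M_z\eta|^2)^{-n},$$
where $M_z$ is an invertible matrix and $C_\eps$ has a positive limit.
\item[(c)] $\operatorname{dist}(\cdot,Z)|\nabla Q|+|\kappa\partial_\kappa Q|+|\eps\partial_\eps Q|\le C_\gamma$.
\item[(d)] $\limsup_{\eps\to0}\int_\U|\partial_1Q-e_1|^q\le\gamma$ for each $\kappa$.
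\end{itemize}
\end{lemma}

\begin{proof}
Let $\chi^0$ be a radially nonincreasing cutoff, equal to $1$ near $0$, with $\int_\U(1-\chi^0)<\gamma/2$. Let $\omega^0$ be the multiple of $\chi^0(\eta)\eps^n(\eps^2+|\eta|^2)^{-n}$ which has the same integral as $\chi^0$. For $M\ge0$, define the diffeomorphism $P(\eta)=R(|\eta|)\eta/|\eta|$ by
$$\int_{|\eta|<R(r)}(1+M\chi^0)=\int_{|\eta|<r}(1+M\omega^0).$$
Both sides are at most $(1+M)|\U|R^n$. Since $\omega^0$ is radially nonincreasing and $|\eps\partial_\eps\omega^0|\le C\omega^0$, differentiation gives
\begin{equation}\label{radial}
|\eta||\nabla P|+|M\partial_MP|+|\eps\partial_\eps P|\le C(1+M).
\end{equation}
For fixed $r>0$ and $\eps\to0$ we have $\liminf R\ge r$ and $\limsup R'\le1$, so that $\limsup|\nabla P|\le C/|\eta|$. By (\ref{radial}) and Fatou's lemma, $\limsup\int|\nabla P-I|^q\le C$, with $C$ independent of $M$.

Let $A_a=\operatorname{diag}(1,a,\dots,a)$ and $f_a=a^{1-n}f\circ A_a^{-1}$, for $0<a\le1$. With $M=a^{1-n}\kappa/(1-\kappa)$, the map $A_aPA_a^{-1}$ pushes $1-\kappa+\kappa\omega^0_a$ to $1-\kappa+\kappa\chi^0_a$. Follow it by the flow, from time $\alpha=a$ to $\alpha=1$, of
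$$\frac{\kappa\chi^0_\alpha}{1-\kappa+\kappa\chi^0_\alpha}\;\frac{(0,\eta_2,\dots,\eta_n)}{\alpha}.$$
This flow transports $1-\kappa+\kappa\chi^0_\alpha$ and preserves $\eta_1$. The composite $J$ therefore pushes $1-\kappa+\kappa\omega^0_a$ to $1-\kappa+\kappa\chi^0$, and its first component satisfies $\limsup\int|\partial_1J^1-1|^q\le Ca^{n-1}$.

Conjugating $J$ by $A_{a'}$ multiplies the other components of $\partial_1J$ by $a'$. For the conjugated map, the upper limit of the mean of $|\partial_1(\cdot)-e_1|^q$ over $A_{a'}\U$ is thus at most $Ca^{n-1}+C_aa'^q$. Choose $a$ small, and then $a'$. By Vitali's theorem, finitely many disjoint homothetic copies of $A_{a'}\U$ fill $\U$ up to measure $\gamma/2$. Put a copy of the construction in each, and let $Z$ be the set of their centers.
\end{proof}

\subsection{Moving a fraction of a tube}

A \emph{tower} for $(b,\mu)$ is a smooth embedding $\phi$ of $\{(s,y):y\in\Sigma,\ 0\le s\le T(y)\}$ in $\T$, in which $b=\partial_s$ and $\mu=ds\,dy$. Here $\Sigma\subset\R^n$ is open and bounded, and $T>0$ is smooth. The arcs $y=\text{const}$ are its \emph{columns}. Functions of $y$ are regarded as functions on $\T$ which vanish off the tower.

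A \emph{move} is a pair $(\theta,F)$, where $0\le\theta\in C_c^\infty(\Sigma)$ and $F$ is the end of an isotopy $F_t\in\Diff$, $F_0=\id$, which is the identity near the endpoints of the columns over $\supp\theta$. Then
$$\mu'=\mu-\theta\mu+F_*(\theta\mu)$$
is smooth. The next lemma applies $F$ to a fraction $\theta$ of the columns, and leaves everything else almost unchanged.

\begin{lemma}\label{tube}
There is $c_1=c_1(d)>0$ with the following property. Assume that $b$ has finitely many zeros and $\frac12\le\mu\le2$. Let $(\theta,F)$ be a move with $\theta\le c_1$ and $F_*(\theta\mu)\le c_1$. Then there are $\Phi_k\in\Diff$ and sets $A_k\subset\{\theta>0\}$ such that $\Phi_{k*}\mu=\mu'$, $1_{A_k}\wto\theta$, and
\begin{equation}\label{twophase}
j\Phi_k-j\,\id-1_{A_k}(jF-j\,\id)\to0\quad\text{in }L^{5/2}.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to obtain (\ref{twophase}) in $L^q$, with the equality $\Phi_{k*}\mu=\mu'$ weakened to
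\begin{equation}\label{almost}
\Phi_{k*}\mu=(1+h_k)\mu',\qquad h_k=O(c_1),\qquad \|h_k\|_1\to0.
\end{equation}
Indeed, we then compose with the maps of Lemma \ref{volume} and use H\"older's inequality, as $\frac1{28}+\frac1q<\frac25$.

We choose $\gamma$, a rotation field $R$, a radius $\delta$, a map $\Psi$, a neighborhood $N$ and finally $\eps$, in this order. Constants $C$ depend only on $b$, $\mu$ and the move. Those in $O(\delta)$ may also depend on $\gamma$ and $R$. Those in $O(c_1)$ are absolute.

\emph{Step 1: sleeves.} We use the charts $\phi_0=\phi$, $\phi_1=F\circ\phi$ and the densities $\mu_0=\mu$, $\mu_1=\mu'$, $\bar\mu=(1-\theta)\mu$. In the chart $\phi_i$, define $\lambda_i$ and $\kappa_i$ by
$$\mu=\lambda_i^{-n}\,ds\,dy,\qquad \kappa_i\,\mu_i=\theta(y)\,ds\,dy.$$
Then $\lambda_0=1$, $\kappa_0=\theta$, $\kappa_1\le4c_1$ and $|\partial_s\kappa_1|\le C\kappa_1$. We have $\bar\mu=(1-\kappa_i)\mu_i$ on the image of $\phi_i$, and $\bar\mu=\mu_i$ elsewhere. Fix $s_0>0$ such that $F_t=\id$ near the points within time $3s_0$ of the ends of the columns over $\supp\theta$. At these points, the objects with indices $0$ and $1$ coincide.

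Fix $\gamma$ and the data of Lemma \ref{cell}, with $C_\gamma\ge1$. Write $b=(b^s,b^y)$ in the chart $\phi_1$, so that $b^y=0$ within time $3s_0$ of the ends. Choose $R(s,y)=e^{\Omega(s,y)}$, with $\Omega$ smooth, skew-symmetric and zero in that region, such that
\begin{equation}\label{align}
\big\|R^{-1}b^y-|b^y|e_1\big\|_{L^q(\{\theta>0\})}\le\gamma/C_\gamma .
\end{equation}
This is obtained by smoothing a bounded measurable $\Omega$ for which the left side vanishes.

Fill $\{\theta>0\}\subset\Sigma$, up to measure $\gamma$, by finitely many disjoint closed balls $y_0+\delta'\bar\U$ with $\delta'\le\delta$. Each ball gives two \emph{sleeves}, of types $0$ and $1$, with charts
$$\psi_0(s,\eta)=\phi_0(s,y_0+\delta'\eta),\qquad \psi_1(s,\eta)=\phi_1(s,y_0+\delta'R(s,y_0)\eta).$$
The arcs $\eta=z\in Z$ are their \emph{cores}. Let $E$ be the union of the parts $s\le2s_0$ and $s\ge T(y_0)-2s_0$ of all sleeves. It is the same for both types. Let $\zeta(s)$ be a cutoff which vanishes near the ends of the sleeve and equals $1$ outside $E$. Define $\Q_i\in\Diff$ in the chart $\psi_i$ by
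$$(s,\eta)\mapsto\big(s,Q_{\zeta(s)\kappa_i(s,y_0),\,\lambda_i(s,y_0)\eps}(\eta)\big),$$
and by the identity outside the sleeves of type $i$. These two maps preserve $E$ and agree on it. Outside $E$, the map $\Q_0$ does not depend on $s$, so it preserves $b$.

\emph{Step 2: moving the cores.} Join $\psi_0$ to $\psi_1$ by embeddings $\psi_t$, by first turning on the rotation and then applying $F_t$. For each zero $p$ of $b$, the points $F_t^{-1}(p)$ form a curve. So, after a small generic translation of the balls, the moving cores avoid the zeros.

Let $m_t(s,\eta)$ be the density of $\mu$ in the chart $\psi_t$; note that $m_0$ is constant. Near a core, define the smooth function $\ell_t(s,\eta)>0$ by
$$n\int_0^{\ell_t}m_t(s,z+u\eta)\,u^{n-1}du=m_0 .$$
The embeddings $(s,\eta)\mapsto\psi_t(s,z+\ell_t\eta)$ all pull $\mu$ back to $m_0\,ds\,d\eta$, and they are stationary near $E$. Their velocity field is therefore $\mu$-divergence-free. The Poincar\'e homotopy formula in $\eta$ gives a potential $A_t$ for it which vanishes near $E$. Cutting $A_t$ off away from the cores, we get a map $G$ as in Lemma \ref{arcs}, with $O=\T\setminus(E\cup\{b=0\})$, such that
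\begin{equation}\label{germ}
G(\psi_0(s,z+\eta))=\psi_1(s,z+\ell_1\eta),\qquad \ell_1=\lambda_1(s,y_0)+O(\delta),\qquad|\partial_s\ell_1|\le C
\end{equation}
near the union $\Gamma$ of the cores of type $0$. Let $\Psi$ be given by Lemma \ref{arcs}, with $r$ large and a small error, and set
$$\Phi=\Q_1\circ\Psi\circ\Q_0^{-1}.$$
This map is the identity on $E$. Let $N$ be a union of cylinders around $\Gamma$, of constant radius in the variable $\eta$, so thin that $\Psi=G$ and (\ref{germ}) hold on $N$. Outside $E$, the set $\Q_0(N)$ consists of the columns over some $A\subset\Sigma$. By (a) and (b), for $N$ thin and $\eps$ small, $A$ occupies a fraction $\theta(y_0)+O(\gamma)$ of each ball. Hence $1_A\wto\theta$ as $\gamma,\delta\to0$.

\emph{Step 3: densities.} Put $\nu_i=(\Q_i^{-1})_*\mu_i$, so that $\nu_0=\nu_1$ on $E$. Put $w_i=\theta\lambda_i^n\,\omega_{\lambda_i\eps}(\eta)$ in the sleeves of type $i$, with $\theta,\lambda_i$ frozen at $y_0$, and $w_i=0$ elsewhere. On a cross-section outside $E$, with $\kappa=\kappa_i(s,y_0)$, property (a) gives
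$$(\Q_i^{-1})_*\big((1-\kappa+\kappa\chi)\mu_i\big)=(1+O(\delta))\,(\bar\mu+w_i\mu).$$
The factor $1-\kappa+\kappa\chi$ is $1+O(c_1)$, and it differs from $1$ by at most $C\gamma$ in the mean. Outside the sleeves, $\nu_i=\mu_i$. Consequently, outside $E$,
\begin{equation}\label{nu}
\nu_i=(1+O(c_1))(1+w_i)\mu,\qquad \|\nu_i-\bar\mu-w_i\mu\|_{L^1(E^c)}\le C\gamma+O(\delta).
\end{equation}
On $N\setminus E$, (b) and (\ref{germ}) give $w_1\circ\Psi=(1+O(\delta))w_0$ for small $\eps$. Outside $N\cup E$, both $w_0$ and $w_1\circ\Psi$ tend to $0$ uniformly as $\eps\to0$. The map $\Psi$ preserves $\mu$ and is as close as we wish to the identity in measure, so $\Psi_*\bar\mu$ is close to $\bar\mu$ in $L^1$. Hence
$$\Psi_*\nu_0=(1+O(c_1))\nu_1,\qquad\|\Psi_*\nu_0-\nu_1\|_1\le C\gamma+O(\delta).$$
Pushing forward by $\Q_1$ gives (\ref{almost}).

\emph{Step 4: velocities.} Outside $E$, the map $\Phi$ sends a column over $A$ to a curve
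$$s\mapsto\psi_1(s,\hat\eta(s)),\qquad \hat\eta(s)=Q_{\kappa_1(s,y_0),\,\lambda_1(s,y_0)\eps}\big(z+\ell_1(s,\eta)\eta\big).$$
By (c) and (\ref{germ}), $|\hat\eta'|\le CC_\gamma$. Thus $j\Phi=jF+O(\delta)$ on these columns.

Any other point outside $E$ is $x=\Q_0(x')$ with $x'\notin N\cup E$. There $\nu_0\le C$, by (\ref{nu}). With $x''=\Psi(x')$, we have $\Phi(x)-x=\Psi(x')-x'+O(\delta)$ and
$$D\Phi(x)-b(x)=\nabla\Q_1(x'')\big(D\Psi(x')-b(x'')\big)+\big(b(x'')-b(x)\big)+(D\Q_1-b)(x'').$$
By (c), $\nabla\Q_1$ is bounded in $L^{29/10}(E^c)$ independently of $\Psi$ and $\eps$. The first two terms are therefore small in $L^q$, by the choice of $\delta$ and $\Psi$. The last term vanishes outside the sleeves of type $1$. Inside them, $\Q_1$ reads
$$(s,y)\mapsto\big(s,\,y_0+\delta'R\,Q(R^{-1}(y-y_0)/\delta')\big)$$
in the chart $\phi_1$, so (c) gives
$$|D\Q_1-b|\le C\big|(\nabla Q-I)(R^{-1}b^y)(s,y_0)\big|+O(\delta)(1+|\nabla Q|).$$
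Integrate over each cross-section and sum over the balls; the sum is a Riemann sum in $y$. By (c), (d) and (\ref{align}), $\int_{E^c}|D\Q_1-b|^q\le C\gamma$ when $\delta$, and then $\eps$, are small. Letting $\gamma\to0$ completes the proof.
\end{proof}

\section{Relaxation, orbit closures and the gradient flow}

\subsection{Superposition of moves}

In this subsection $b$ is divergence-free and aperiodic, towers refer to $(b,1)$, and $D$, $j$ refer to $b$. Performing several moves in succession produces an error in the density which is of second order in $L^1$.

\begin{lemma}\label{several}
Let $c>0$ be small in terms of $d$. Let $(\theta_i,F_i)_{i\le L}$ be moves on one tower, with $\sum\theta_i\le c$ and $\sum F_{i*}\theta_i\le4c$, and set $\bar\rho=1+\sum(F_{i*}\theta_i-\theta_i)$. There are $\Phi_k\in\Diff$ and disjoint sets $A_{1,k},\dots,A_{L,k}\subset\Sigma$ such that $1_{A_{i,k}}\wto\theta_i$ and
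\begin{equation}\label{multi}
j\Phi_k-j\,\id-\sum_i1_{A_{i,k}}(jF_i-j\,\id)\to0\quad\text{in }L^{5/2}.
\end{equation}
The densities $\rho_k=\Phi_{k*}1$ satisfy $|\rho_k-1|\le5c$, $\rho_k\wto\bar\rho$ and, for all continuous $w\ge0$,
$$\limsup_k\int w|\rho_k-\bar\rho|\le70c^2\int w.$$
\end{lemma}

\begin{proof}
Let $\zeta_i:\T\to[0,1]$ be continuous, zero near the ends of the columns over $\supp\theta_i$, and equal to $1$ where $F_i\ne\id$. Then $\sigma_i=\zeta_i\theta_i$ is continuous and $F_{i*}\sigma_i-\sigma_i=F_{i*}\theta_i-\theta_i$. By induction on $L$, we construct the maps and sets so that, in addition,
\begin{equation}\label{induct}
\begin{gathered}
\rho_k=1+\sum_i(F_{i*}\sigma_{i,k}-\sigma_{i,k}),\\
\sigma_{i,k}\wto\sigma_i,\qquad 0\le\sigma_{i,k}\le(1+7c)\sigma_i+o(1)\ \text{ uniformly}.
\end{gathered}
\end{equation}
This implies the claims on $\rho_k$ for large $k$, because
$$|\sigma_{i,k}-\sigma_i|\le\sigma_i-\sigma_{i,k}+14c\,\sigma_i+o(1).$$

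Suppose the first $L-1$ moves have been made. Put $\Theta=\sum_{i<L}\theta_i$ and $A_k=\bigcup_{i<L}A_{i,k}$. Let $V_k$ be the open set of $y$ whose whole column is displaced by less than $\eps_k$ under $\Phi_k$. By (\ref{multi}) and the Sobolev inequality on each column, if $\eps_k\to0$ slowly, then $V_k$ contains $\supp\theta_L\setminus A_k$ up to measure $o(1)$. Choose $\theta^k\in C_c^\infty(V_k)$ with
$$0\le\theta^k\le\frac{\theta_L}{1-\Theta},\qquad \theta^k-(1-1_{A_k})\frac{\theta_L}{1-\Theta}\to0\ \text{ in }L^1.$$
Then $\theta^k\wto\theta_L$. The functions $\sigma_{L,k}=\zeta_L\,\rho_k\,(\theta^k\circ\Phi_k^{-1})$ satisfy the second line of (\ref{induct}), since $\rho_k\le1+5c$ and $\eps_k\to0$.

Now $\Phi_k\circ\phi$ is a tower for $(\Phi_{k*}b,\rho_k)$. For large $k$, $(\theta^k,F_L)$ is a move on it, and the two quantities to be bounded in Lemma \ref{tube} are at most $7c$. Compose $\Phi_k$ with a map far enough along the sequence given by that lemma, and let $A_{L,k}$ be the corresponding set. It meets $A_k$ in a set of measure $o(1)$, which we remove from $A_{L,k}$. As $|j\Phi_k|^{5/2}$ is equi-integrable, (\ref{multi}) and (\ref{induct}) hold for $L$ moves.
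\end{proof}

We next decompose a random map into moves.

\begin{lemma}\label{choice}
Let $Y$ be an incompressible random map with values in a $C^\infty$-compact set, and with $|DY|\le K$. Let $\Lambda$ be admissible and $\eps>0$. There are finitely many moves $(\theta_i,F_i)$ on one tower such that:
\begin{itemize}
\item[(i)] $\sum\theta_i\le1$, $\sum F_{i*}\theta_i\le4$, and both sums are within $\eps$ of $1$ in $L^1$;
\item[(ii)] $\sum\int\theta_i\,g(x,jF_i)\le\E\Lambda(Y)+\eps$;
\item[(iii)] $\sum\int\theta_i(|DF_i|-K-1)_+^{5/2}\le\eps$, and $|F_i-\id|\le1+\sup|Y-\id|$ where $\theta_i>0$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to obtain errors which tend to $0$ with $\eps$.

\emph{Step 1: the tower.} Choose finitely many closed $n$-discs transverse to $b$, in distinct hyperplanes, whose orbits fill measure more than $1-\eps$. They intersect in null subsets, so by Vitali's theorem we may assume that they are disjoint. Let $\Sigma_0$ be their union, and let $s_1>0$ be such that the flow embeds the collar $[-5s_1,5s_1]\times\Sigma_0$.

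Take smooth nondecreasing functions $\alpha,\beta$ on $[0,\infty)$, such that $\beta$ goes from $0$ to $\beta_0$ on $[s_1,2s_1]$ and $\alpha$ goes from $0$ to $1$ on $[3s_1,4s_1]$, both being constant elsewhere. We take $\beta_0\le\eps$ so small that, for $|z|\le1$, the map $x\mapsto x+\beta(|s|)z$ is injective on the collar, with Jacobian at least $\frac12$. Let $z$ be an independent random vector with a smooth density supported in the unit ball, and let $\varrho$ be the density of $\beta_0z$. Replace $Y$ by a close approximation taking finitely many of its values, so that
\begin{equation}\label{mollified}
(\E\rho_Y)*\varrho\le1+\eps .
\end{equation}

The return map of $\Sigma_0$ preserves the flux measure and is aperiodic. By Rokhlin's lemma, some set $\Sigma_1\subset\Sigma_0$ of arbitrarily small flux meets almost all its orbits. Consider the flow segments $0\le s<T(y)$ between successive visits to $\Sigma_1$. Keep those which start from a large compact subset, on which $T$ agrees locally with a smooth return time to the interior of $\Sigma_0$. Put $\ell=\min(s,T-s)$ and truncate the segments to $\ell\ge s_1/2$. A local diffeomorphism which is injective on a compact set is injective near it, so these segments can be thickened to a tower of measure more than $1-2\eps$. Its part $\{\ell\le4s_1\}$ lies in the collar, with $\ell$ equal to the time distance to $\Sigma_0$. This part has measure as small as we wish, with all the previous choices fixed.

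\emph{Step 2: following $Y$.} Fix a value of $Y$ and a column. On the column, consider the homotopy $\id+t\alpha(\ell)(Y-\id)$, $0\le t\le1$. Since $d\ge4$, general position makes it an isotopy of embedded arcs after a $C^1$-small perturbation, supported away from $t=0$ and from $\{\ell\le2s_1\}$. Extend it to an ambient isotopy which is the identity near the latter part of the column, and call its end $F$. On nearby columns, $jF$ is as close as we wish to $j(\id+\alpha(\ell)(Y-\id))$.

Let $\vartheta\in C_c^\infty(\Sigma;[0,1])$ satisfy $\int_{\T}\vartheta>1-2\eps$. A partition of unity gives finitely many such moves $(\theta,F)$, for which the weights $\theta$ attached to a given value of $Y$ add up to $\vartheta$ times the probability of that value.

\emph{Step 3: spreading the density.} On the columns over $\supp\theta$, set $F^z=F+\beta(\ell)z$. This is a local diffeomorphism. We split $\E\sum F^z_*\theta$ into three contributions. That of $\{\ell\le2s_1\}$ is at most $2$ and has small mass. That of $\{2s_1<\ell<4s_1\}$ is at most $\|\varrho\|_\infty$ times its mass, hence at most $\eps$. That of $\{\ell\ge4s_1\}$ is at most $1+2\eps$, by (\ref{mollified}). So the sum is at most $3+3\eps$. Since its mass exceeds $1-2\eps$, it is $O(\eps)$-close to $1$ in $L^1$.

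Moreover, $jF^z=jY+O(\eps)$ on $\{\ell\ge4s_1\}$. Elsewhere $jF^z$ is bounded independently of $\Sigma_1$. Hence (i)--(iii) hold for the pairs $(\theta,F^z)$ after averaging in $z$. As $F^z_*\theta$ depends continuously on $z$ in the uniform norm, we may replace this average by a finite one, over generic values of $z$.

It remains to turn these pairs into moves. If $F^{tz}$ has a double point on a given column for some $t\in[0,1]$, then $z\in\R\,(F(x)-F(x')+\mathbb Z^d)$ for two points $x,x'$ of that column. These $z$ form a null set, since $d>3$. By Fubini's theorem, for a.e.\ $z$ and a.e.\ column, all the maps $F^{tz}$ embed this column, and hence a neighborhood of it. Decrease $\theta$ by an $L^1$-small amount, subdivide it by a partition of unity, and extend the isotopies ($F_t$ followed by $F^{tz}$) to $\T$. This gives the required moves.
\end{proof}

\subsection{Proof of Theorem \ref{relax}}

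We begin with a regularization. Suppose that random maps $Y_k$ satisfy $\E\rho_{Y_k}\wto1$, and let $z$ be as in the last proof. If $r_k\to0$ slowly, then $\E\rho_{Y_k+r_kz}\to1$ in $C^2$. Moser's construction \cite{Mos} gives $S_k\in\Diff$ such that
\begin{equation}\label{regularize}
S_k\to\id\text{ in }C^1,\qquad S_k\circ(Y_k+r_kz)\text{ is incompressible}.
\end{equation}

Let $m=\inf_{\SDiff}\Lambda$. We must show that $m\le\E\Lambda(Y)$ for every incompressible $Y$. The functional $\Lambda$ is continuous on $\W$, with quadratic growth, and smooth maps are dense in $\W$ by Friedrichs' lemma. Approximating $Y$ by random maps with finitely many smooth values and using (\ref{regularize}), we may assume that $Y$ is as in Lemma \ref{choice}. Adding to $\Lambda$ an arbitrarily small multiple of $\|DX\|_2^2$ and enlarging $K$, we may also assume that $\Lambda(X)\le m+1$ implies $\|DX\|_2\le K$.

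Fix a small $c>0$, and $X\in\SDiff$ with $\Lambda(X)\le m+c^2$. Replace $B$, $Y$, $\Lambda$ by $b=X_*B$, $Y\circ X^{-1}$, $\Lambda(\cdot\circ X)$. This changes neither $m$, $K$, $\E\Lambda(Y)$, nor the Lipschitz constant of $\sqrt g$ in $V$. So we may take $X=\id$, with $\|b\|_2\le K$.

Apply Lemma \ref{several} to $(c\theta_i,F_i)$, where the moves come from Lemma \ref{choice}. By (\ref{multi}),
$$\Lambda(\Phi_k)\to\int\Big(1-c\sum\theta_i\Big)g(x,j\,\id)+c\sum\int\theta_i\,g(x,jF_i).$$
Let $\eps\to0$ and take a diagonal sequence. With $h_k=\Phi_{k*}1-1$ and $w=|b|^2+(K+1)^2$, we obtain
\begin{gather*}
\limsup\Lambda(\Phi_k)\le(1-c)(m+c^2)+c\,\E\Lambda(Y),\\
|h_k|\le5c,\qquad h_k\wto0,\qquad\limsup\int w\,h_k^2\le350\,c^3\int w,\\
|D\Phi_k|\le\sqrt{w\circ\Phi_k}+e_k,\qquad \|e_k\|_{5/2}\to0,\qquad\sup_k\|j\Phi_k\|_{5/2}<\infty .
\end{gather*}
Let $S_k$ be given by Lemma \ref{volume} with $\mu=1$. Then $S_k\Phi_k\in\SDiff$. The estimate of that lemma, used with $r=2$ for the term $\sqrt w$ and with $r=10$ for the term $e_k$, gives
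$$\limsup\|D(S_k\Phi_k)-D\Phi_k\|_2\le C(K+1)c^{3/2}.$$
The change in position tends to $0$ uniformly. By the $L^{5/2}$ bound and Vitali's convergence theorem, it has no effect on $\Lambda$ in the limit. Therefore
$$\sqrt m\le\sqrt{(1-c)(m+c^2)+c\,\E\Lambda(Y)}+Cc^{3/2},$$
with $C$ independent of $c$. Squaring, dividing by $c$ and letting $c\to0$, we get $m\le\E\Lambda(Y)$.

If $Y\in\W$ and $\rho_Y=1$, the choice $\Lambda(X)=\|jX-jY\|_2^2$ shows that $Y$ is in the closure of $\SDiff$. For a general $Y\in\W$, let $z$ be a centered Gaussian vector of small variance. The density $\E\rho_{Y+z}$ is smooth and positive, so it equals $S_*1$ for some $S\in\Diff$. The random map $S^{-1}\circ(Y+z)$ is incompressible. Taking $\Lambda(X)=\|j(S\circ X)-jY\|_2^2$, we find $\inf_{\SDiff}\Lambda\le\E|z|^2$. Thus $Y$ is in the closure of $\Diff$.\qed

\subsection{Proof of Theorem \ref{orbit}}

Flows are lifted to $\R^d$. The operator $D$ is skew-adjoint on $L^2$, and $\bar B$ is the orthogonal projection of $B$ on its kernel. An element $X\in\SDiff$ has bounded displacement, so the rotation vector of $X_*B$ at $X(x)$ is $\bar B(x)$. Hence $\nu_B$ is constant on the orbit.

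\emph{Part (ii).} The preceding remark gives $\|X_*B\|_2\ge\|\bar B\|_2$. Conversely, consider the heat flow of the field lines,
$$X_t(a)=\int_\R(4\pi t)^{-1/2}e^{-s^2/4t}\varphi_s(a)\,ds.$$
We have $DX_t=e^{tD^2}B\to\bar B$ in $L^2$ as $t\to\infty$. If $z$ is uniform in $[0,1]^d$, then $X_t+z$ is incompressible. Theorem \ref{relax} with $\Lambda(X)=\|DX\|_2^2$ gives the opposite inequality.

\emph{Necessity in (i).} Let $B_k\in\mathcal O(B)$ tend to $B'$ in $L^2$, and let $\varphi^k$, $\varphi'$ be the flows. Since $\varphi^k$ preserves volume and $B'$ is Lipschitz, Gronwall's lemma gives $\varphi^k_T\to\varphi'_T$ in $L^2$ for each $T$. Both measures in (\ref{order}) have compact support, so we may take $\psi$ Lipschitz. By Jensen's inequality,
$$\int\psi\,d\nu_B=\int\psi(\bar B_k)\le\int\psi\Big(\frac{\varphi^k_T-\id}T\Big).$$
Let $k\to\infty$, and then $T\to\infty$.

\emph{Sufficiency in (i).} By Strassen's theorem \cite{St}, (\ref{order}) provides random vectors $V,V'$ with laws $\nu_B,\nu_{B'}$ and $\E(V'|V)=V$. Given them, draw a point from Lebesgue measure conditioned on $\bar B'=V'$. Let $\pi_v$ be the law of this point given $V=v$. Then $\pi_v$ is invariant under $\varphi'$, and
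$$\int B'\,d\pi_v=v,\qquad\int\pi_v\,d\nu_B(v)=1 .$$

Fix $\eps>0$, an integer $N$, and $T>N$. An aperiodic measure-preserving flow has a measurable cross-section with return times in $[T,2T]$ \cite{Kr}. It cuts almost every orbit of $B$ into segments $\varphi_s(a)$, $0\le s<T_a$. Divide each segment into $N$ equal parts. Map each part to a piece of orbit of $B'$ of the same duration, the $N$ starting points being independent with law $\pi_{\bar B(a)}$. The image of a point $x$ then has law $\pi_{\bar B(x)}$, so the mean image of Lebesgue measure is Lebesgue measure.

Lift the pieces so that each starts within $\sqrt d$ of the end of the previous one, and the first within $\sqrt d$ of $a$. Let $J$ be the gap between the end of the last piece and $\varphi_{T_a}(a)$. The displacements along the pieces are independent, of size $O(T/N)$, with total mean $T_a\bar B(a)$. Hence, for every point $x$ of the segment,
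$$\E|J|^2\le CN^2+\frac{CT^2}N+C\sup_{|s|\le2T}|\varphi_s(x)-x-s\bar B(x)|^2 .$$
By the ergodic theorem, the integral in $x$ of the last term is $o(T^2)$.

Close the $N$ small gaps by linear corrections on time intervals of length $1$, and close $J$ by a linear correction on the final interval of length $\eps T$. We obtain a random map $Y$ with bounded displacement which is uniformly Lipschitz along the orbits of $B$, so that $Y\in\W$. The measure $\E\rho_Y$ is within $2(\eps+N/T)$ of Lebesgue measure in total variation. The admissible functional $\Lambda(X)=\|DX-B'\circ X\|_2^2$ satisfies
$$\E\Lambda(Y)\le C\Big(\eps+\frac NT+\frac1{\eps T^2}\int\E|J|^2\,dx\Big).$$
Let $T\to\infty$, then $N\to\infty$, then $\eps\to0$. By (\ref{regularize}), there are incompressible random maps with $\E\Lambda\to0$. Since $\Lambda(X)=\|X_*B-B'\|_2^2$ on $\SDiff$, Theorem \ref{relax} completes the proof.\qed

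\subsection{Proof of Theorem \ref{flow}}

By Moser's theorem, $(B^0,\rho^0)=(B_{X^0},\rho_{X^0})$ for some $X^0\in\Diff$ and some divergence-free aperiodic $B$. Smooth solutions of (\ref{transport}) issued from $(B_X,\rho_X)$ correspond to paths $X_t$ in $\Diff$ issued from $X$, and $\int\rho|v|^2=\|\partial_tX_t\|_2^2$. We claim that
\begin{equation}\label{distance}
\mathbf d\big((B_X,\rho_X),(B_{X'},\rho_{X'})\big)\le\|X-X'\|_2\qquad\text{for }X,X'\in\Diff.
\end{equation}

Take any path $X_t$ from $X$ to $X'$, and let $a_l$ be the centers of the cells of a cubic grid of mesh $\delta$. The paths $X_t(a_l)$ are homotopic to the straight ones with the same lifted endpoints. Collisions have codimension $d\ge3$, so a small perturbation of this homotopy avoids them. By isotopy extension with parameters, we may therefore modify $X_t$, keeping its endpoints, so that all the paths $X_t(a_l)$ are $C^1$-close to straight.

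Let $P$ be a product of circle diffeomorphisms which preserves each cell and sends nearly all of it close to its center. The maps $P_u=(1-u)\id+uP$ are diffeomorphisms, and the paths $X\circ P_u$ and $X'\circ P_u$ have length $O(\delta)$. If $P$ contracts enough, the path $X_t\circ P$ has length at most $\|X-X'\|_2+O(\delta)$. Concatenating and reparametrizing these three paths proves (\ref{distance}).

Let $J_\tau X$ be the minimizer on $\W$ of the quadratic functional
$$\mathcal G_X(X')=\frac12\|DX'\|_2^2+\frac1{2\tau}\|X'-X\|_2^2 .$$
The map $J_\tau$ is affine, with linear part $(1-\tau D^2)^{-1}$, so it is nonexpansive on $\W$. Suppose that $X^k\in\Diff$ represents $(B^k,\rho^k)$. By (\ref{distance}) and the density of $\Diff$ in $\W$, the infimum in the next step of the scheme is at most $\min_\W\mathcal G_{X^k}$. Lifting a nearly optimal path from $(B^k,\rho^k)$ to $(B^{k+1},\rho^{k+1})$, we get a representative $X^{k+1}$ with
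$$\mathcal G_{X^k}(X^{k+1})\le\min_\W\mathcal G_{X^k}+2\tau^3 .$$
For $\tau\le1$ this implies $\|jX^{k+1}-j(J_\tau X^k)\|_2\le2\tau^{3/2}$, and hence
$$\|jX^k-j(J_\tau^kX^0)\|_2\le2k\tau^{3/2}\to0.$$
By the spectral theorem, $J_\tau^kX^0$ converges in $\W$ to the solution at time $t$ of $\partial_tX=D^2X$ issued from $X^0$. Since $D$ is the derivative along the field lines, this solution is $a\mapsto X(t,0,X^0(a))$. Both conclusions follow from the convergence in $\W$.\qed

\section{Appendix: proof of Lemma \ref{volume}}

We combine Moser's flow method with Yudovich's estimates for the two-dimensional Euler equations \cite{Yu,MB}. The use of exponential integrability to obtain Sobolev bounds on a flow is also known; see \cite{CJ}. Omitting the index $k$, consider
\begin{equation}\label{yud}
\partial_tu+\nabla\cdot(uv)=0,\qquad v=\mu^{-1}\nabla\Delta^{-1}u,\qquad u_0=h\mu,
\end{equation}
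and let $S_t$ be the flow of $v$. A smooth solution exists for a short time, by the same iteration as for the Euler equations. The function $\mu-tu$ solves the same continuity equation as $u$. Hence
$$S_{t*}\big((1+th)\mu\big)=\mu,\qquad\frac{u_t}\mu\circ S_t=\frac h{1+th}.$$
For $c_0\le\frac12$ and $t\le1$, it follows that $|u|\le8c_0$, and that the Jacobian of $S_t$ is bounded above and below by absolute constants. Since $\mu\nabla\cdot v=u-v\cdot\nabla\mu$, we have
$$\frac d{dt}\|u\|_{C^1}\le C_\mu(1+\|\nabla v\|_\infty)(1+\|u\|_{C^1}),\qquad\|\nabla v\|_\infty\le C_\mu\log(2+\|u\|_{C^1}).$$
So the solution remains smooth up to $t=1$, and we let $S_k$ be the time-one map.

The fields $v$ are log-Lipschitz uniformly in $k$, so the maps $S_t$ are equicontinuous. For continuous $\psi$, we deduce that $\int\psi\,u_t=\int(\psi\circ S_t)h_k\mu\to0$ as $k\to\infty$, uniformly in $t$. By compactness, $\nabla\Delta^{-1}u_t\to0$ uniformly. Thus $S_t\to\id$ uniformly and, with $\mathcal R=\nabla^2\Delta^{-1}$,
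$$|\nabla v|\le4|\mathcal Ru|+o(1)\qquad\text{uniformly}.$$

We may assume that $w$ is smooth. For $p\ge2$, the operator $\mathcal R$ has norm at most $Cp$ on $L^p$, and its commutator with $w^{1/p}$ is compact. Therefore $a_k=\int_0^1|\nabla v_t|\circ S_t\,dt$ satisfies
$$\limsup_k\int w\,a_k^p\le(Cp)^p\limsup_k\int w|h_k|^p\le(Cp)^pc_0^{p-2}\limsup_k\int w\,h_k^2,$$
where $C$ depends only on $d$. Also, for large $k$, we have $\|a_k\|_p\le Cpc_0$ for all $p\ge2$ at once. By Gronwall's lemma, for integers $2\le r\le28$,
$$|\nabla S_k-I|^r\le(e^{a_k}-1)^r\le\sum_{p\ge2}\frac{(28\,a_k)^p}{p!}.$$
If $c_0$ is small in terms of $d$, the integrals of these terms against $w$ are dominated by a convergent geometric series. We can then take the upper limit term by term, which gives the estimate.\qed

\end{document}
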